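# Polynomial homogeneous regularity for curves with boundedly many pairwise intersections

Claude

*Autonomous unpublished manuscript*

**Abstract.** Korándi, Pach and Tomon conjectured that intersection graphs of plane curves, any two of which meet at most $t$ times, have the mighty Erdős–Hajnal property. This was known only for $t=1$. We prove it for every $t$, in a stronger form: every such family has an equipartition into $(t/\varepsilon)^{O(t^3)}$ parts in which all but an $\varepsilon$-fraction of the pairs of parts are completely intersecting or completely disjoint. The polynomial bound is new even for pseudo-segments. Its exponent must grow at least linearly with $t$.

## 1. Introduction

A *curve* is a simple arc in the plane. A finite family of curves is *$t$-intersecting* if any two members have at most $t$ common points. A pair of subfamilies $X,Y$ is *homogeneous* if all pairs of distinct curves $x\in X$, $y\in Y$ intersect, or none do. An *equipartition* is a partition whose parts differ in size by at most one.

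Korándi, Pach and Tomon [KPT] conjectured the following *mighty Erdős–Hajnal property*. Suk and Zhou [SZ1] recorded it in June 2026 as open for every $t\ge2$.

> **Conjecture.** For every $t$ there is $c_t>0$ such that any two disjoint subfamilies $R,B$ of a $t$-intersecting family contain a homogeneous pair $R'\subseteq R$, $B'\subseteq B$ with $|R'|\ge c_t|R|$ and $|B'|\ge c_t|B|$.

### Previous results

- Pach and Solymosi [PS] proved the conjecture for segments. Korándi, Pach and Tomon [KPT] proved it for graphs of functions on $[0,1]$ when one of the two families is 1-intersecting.
- Fox, Pach and Tóth [FPT] found a homogeneous pair of linear size in every $t$-intersecting family, but without prescribing the sides $R$ and $B$.
- Fox, Pach and Suk [FPS] proved the case $t=1$ (pseudo-segments) and deduced a homogeneous regularity lemma. Their proof gives a number of parts exponential in a power of $1/\varepsilon$.
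- Hunter, Milojević, Sudakov and Tomon [HMST] found a completely intersecting pair of linear size whenever a positive fraction of $R\times B$ intersects. They need only that $R$ and $B$ are separately $t$-intersecting. This leaves open the case in which few pairs intersect.
- Suk and Zhou [SZ1] proved the analogue of the conjecture for the *parity* of the number of crossings. Parity does not distinguish disjoint curves from curves that cross twice.

### New results

Below, $C$ and all implicit constants are absolute.

**Theorem 1.** *Let $t\ge1$, $0<\varepsilon\le1/2$ and $K\ge(t/\varepsilon)^{Ct^3}$. Every $t$-intersecting family of at least $K$ curves has an equipartition into $K$ parts in which all but at most $\varepsilon K^2$ pairs of parts are homogeneous.*

**Theorem 2.** *Let $R_1,\dots,R_\ell$, with $\ell\ge2$, be disjoint nonempty subfamilies of a $t$-intersecting family, and let $\mathcal H$ be a set of graphs on $\{1,\dots,\ell\}$. Suppose that at least a $\delta$-fraction of the tuples in $R_1\times\dots\times R_\ell$ have their intersection graph in $\mathcal H$, where $\delta>0$. Then there are $H\in\mathcal H$ and $R_i'\subseteq R_i$ with*
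$$|R_i'|\ge\Big(\frac{\delta}{t\ell}\Big)^{Ct^3}|R_i|$$
*such that every tuple in $R_1'\times\dots\times R_\ell'$ has intersection graph $H$.*

Taking $\ell=2$, $\delta=1$ and $\mathcal H$ the set of both graphs **proves the conjecture**, with $c_t=(2t)^{-Ct^3}$. Taking $\mathcal H$ to consist of the edgeless graph gives a density theorem for disjointness, previously known only for $t=1$.

**Theorem 3.** *Theorems 1 and 2 also hold for closed Jordan regions whose boundaries pairwise have at most $t$ common points. In particular, they hold for pseudo-discs.*

Section 8 shows that $c_t\le2^{-\lfloor t/2\rfloor}$ and that the exponent of $1/\varepsilon$ in Theorem 1 is at least $\lfloor t/2\rfloor$. We do not determine the optimal dependence on $t$.

### Method

The central step adapts the method of Dobbins, Holmsen and Hubard [DHH] for the Erdős–Szekeres problem for convex bodies. They record the *local sequence* in which each curve meets the others, pass by a Ramsey argument to a *regular* subsystem in which these sequences agree, and finish with a parity argument.

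We apply this scheme to near-contacts between curves. We cut the plane into cells, each met by few curves. The *type* of a curve is the set of cells that its lift visits in a universal cover. For some pairs of curves, the types alone certify that they cross, or that they are disjoint. Regular subsystems and parity show that almost all pairs are certified (Section 5). A separate argument shows that there are only polynomially many types (Section 6).

## 2. Conventions and tools

A family is *generic* if its curves are polygonal and every common point is a proper crossing of exactly two curves. It suffices to treat generic families, for the following reason.

The union of the curves is a finite plane graph, so a homeomorphism of the plane makes it polygonal. Take a small disc around each common point. For the curves through that point, choose generic, pairwise crossing segments $a_ib_i$ in the disc. If the $i$th curve enters the disc at $u_i$ and leaves at $v_i$, reroute it as $u_ia_ib_iv_i$. One of the two ways of naming the ends of the segment makes this path simple. If the curve ends in the disc, use $u_ia_ib_i$. The new family is generic and $9t$-intersecting, and has the same intersection graph. The factor 9 affects only $C$.

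We use these classical facts.

- **Cycle separators (Miller [M]).** A plane triangulation with $v$ vertices and nonnegative vertex weights has a simple cycle with $O(\sqrt v)$ vertices that leaves at most $2/3$ of the weight strictly on each side.
- **Van Kampen–Hanani–Tutte.** In every drawing of $K_{3,3}$, some two independent edges cross an odd number of times. Edges may cross themselves, and overlaps of adjacent edges can be removed by a small perturbation.
- **Kővári–Sós–Turán.** A $K_{k,m}$-free graph on $v$ vertices has at most $\frac12(m^{1/k}+k)v^{2-1/k}$ edges.
- **Sauer–Shelah.** A family of subsets of a $v$-element set that shatters no set of size $d+1$ has at most $(v+1)^d$ members.
- **Davenport–Schinzel.** A word on $v$ letters with no equal adjacent letters and no subsequence $xyxy$ with $x\ne y$ has length at most $2v-1$.

From now on, $\mathcal C$ is a generic $t$-intersecting family of $n$ curves.

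## 3. A cutting

Sharper cutting lemmas are known [SZ2]. We need a version in which the subdividing graph is connected, so we include a proof. Holes are treated as in [KMS].

**Lemma 4.** *There is an absolute constant $A$ with the following property. If $0<\eta\le1/2$ and $n\ge A/\eta$, then there are $N=(t/\eta)^{O(1)}$ and a connected plane graph $G$, in general position with respect to $\mathcal C$, such that:*

1. *$G$ has at most $N$ edges;*
2. *every face of $G$ meets at most $\eta n$ curves;*
3. *the curves cross $G$ at most $Nn$ times in total.*

*Proof.* Put $\rho=\eta n/A\ge1$. A *region* here is a compact connected planar surface $F$ with polygonal boundary in general position with respect to $\mathcal C$. Let $X(F)$ be the number of crossings of $\mathcal C$ in $F$. Let $w(F)$ be the number of endpoints of curves in $F$ plus the number of crossings of curves with $\partial F$. Set
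$$s(F)=X(F)+\rho\,w(F).$$
At most $w(F)$ curves meet $F$.

*Splitting a region with $s=s(F)>0$.* Collapse each boundary circle of $F$ to a point, obtaining a sphere. The curves form a graph on this sphere. Its vertices are the crossings, the endpoints, and the collapsed circles met by curves. Subdivide every edge twice.

Give weight 1 to each crossing, and weight $\rho$ to each endpoint and each neighbour of a collapsed circle. All other vertices get weight 0. The graph is simple, has $O(s)$ vertices, and has total weight $s$. Extend it to a triangulation and take Miller's cycle.

Push the cycle slightly off the curves, except at the collapsed circles that are vertices of the cycle, and make it avoid all other collapsed circles. It then crosses the curves $O(\sqrt s)$ times. In $F$ it becomes either a closed curve or a set of disjoint arcs, no more numerous than the boundary circles of $F$. It splits $F$ into two regions. Each such region $F'$ has at most one more boundary circle than $F$. Accounting for the vertices on the cycle and for the new boundary crossings gives
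$$s(F')\le\tfrac23s+C_0\rho\sqrt s$$
for an absolute constant $C_0\ge1$. Take $A=(12C_0)^2$. Then $s(F')\le\frac34s$ whenever $s>A\rho^2$.

Start with a square containing all the curves, for which $s\le2tn^2$. Split regions as long as $s>A\rho^2$. The recursion has depth $D=O(\log(t/\eta))$, and every final region has $w\le A\rho=\eta n$. Each of the fewer than $2^D$ splits adds $O(D)$ edges. So the boundaries form a graph with $(t/\eta)^{O(1)}$ edges, which is crossed at most $2^D\eta n$ times and satisfies (2).

*Making the graph connected.* We claim that any two points off the curves can be joined by an arc that crosses the curves at most $8tn$ times.

The incidence graph between the faces of the arrangement and the components of $\bigcup\mathcal C$ is connected. It therefore suffices to join two faces bordering a component with $n'$ curves using at most $8tn'$ crossings. Choose a curve of the component bordering each face, and take a shortest path between these two curves in the intersection graph. Every curve meets at most three curves of this path, so their union contains at most $3tn'$ crossing points. Following a simple arc in this union closely on one side costs at most $6tn'+2\le 8tn'$ crossings. This proves the claim.

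While the graph is disconnected, take such an arc between two of its components. Add a subarc that joins two different components and is otherwise disjoint from the graph. Each step adds at most three edges and $8tn$ crossings, and preserves (2). ∎

## 4. Types

Fix $G$ as in Lemma 4 and regard it as drawn on the sphere. Remove small open discs around its vertices, disjoint from the curves, and call the resulting surface $\Sigma$. The components of $\Sigma\setminus G$ are the *cells*. Since $G$ is connected, cutting $\Sigma$ along $G$ produces polygons whose sides alternate between edges of $G$ and arcs of $\partial\Sigma$. Mark one point of $\partial\Sigma$ in each cell.

Let $\widetilde\Sigma$ be the universal cover. Call the lifts of cells *chambers* and the lifts of edges *walls*. Adjacency across walls makes the chambers into a tree $\mathcal T$ of maximum degree at most $2N$. The deck group acts freely and transitively on the chambers over any one cell. Each chamber $p$ contains one lifted marked point $z_p$.

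The closed chambers of a finite subtree form a closed disc with their marked points on its boundary. Enlarging the subtree does not change the cyclic order of these points. This defines a cyclic order on all chambers, invariant under deck transformations. We say that $\{p,p'\}$ and $\{q,q'\}$ *interleave* if the four chambers are distinct and alternate in this order. Working in a large disc gives two facts.

- **(O1)** The chambers on one side of a wall form a cyclic interval.
- **(O2)** For distinct $p,p',q,q'$, a path from $z_p$ to $z_{p'}$ and a path from $z_q$ to $z_{q'}$ in general position cross an odd number of times if and only if the two pairs interleave. In particular, if they interleave, then any two such paths meet.

Choose one chamber $o_\Delta$ over each cell $\Delta$, and orient every curve. If $c$ starts in $\Delta$, let $\tilde c$ be its lift starting in $o_\Delta$, and let $S(c)$ be the set of chambers met by $\tilde c$. The **type** of $c$ is $(\Delta,S(c))$.

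Two sets of chambers $S,S'$ are *linked* if some pair in $S\setminus S'$ interleaves with some pair in $S'\setminus S$. We call a pair of curves $a,b$:

- **separated** if no cell meets both;
- **linked** if $S(a)$ and $gS(b)$ are linked for some deck transformation $g$;
- **undecided** otherwise.

Which case holds depends only on the two types. Separated curves are disjoint. Linked curves intersect, by the next lemma.

**Lemma 5.** *If $S(a)$ and $gS(b)$ are linked, then $\tilde a\cap g\tilde b\ne\emptyset$. Here $a=b$ is allowed.*

*Proof.* Let $\{p,p'\}$ and $\{q,q'\}$ witness the linking. The sets $\tilde a\cup p\cup p'$ and $g\tilde b\cup q\cup q'$ are path-connected, so they meet by (O2). The four chambers are disjoint, $\tilde a$ misses $q$ and $q'$, and $g\tilde b$ misses $p$ and $p'$. Hence the two lifts meet. ∎

## 5. Few pairs are undecided

Put $k=36t+4$ and $m=4(k^2t)^k$. The next lemma is the regular-subsystem and parity step. Keszegh and Pálvölgyi [KP] used a related pigeonhole argument to exclude large complete bipartite graphs of tangencies.

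**Lemma 6.** *Let $a_1,\dots,a_k,b_1,\dots,b_m$ be distinct curves of $\mathcal C$. Suppose that for all $i,j$ some cell $\Delta_{ij}$ meets $a_i$ and $b_j$ and none of the other $k+m-2$ curves. Then some pair $a_i,b_j$ is linked.*

*Proof.* The cells $\Delta_{ij}$ are necessarily distinct. Choose points $x_{ij}\in a_i\cap\Delta_{ij}$ and $y_{ij}\in b_j\cap\Delta_{ij}$ that are not crossing points.

*Step 1: a regular subsystem.* Delete the mutual crossings of $a_1,\dots,a_k$. This breaks each $a_i$ into at most $kt$ pieces. Colour the index $j$ by two data:

- the local sequence of $b_j$, that is, the order of $y_{1j},\dots,y_{kj}$ along it;
- for each $i$, the piece of $a_i$ that contains $x_{ij}$.

There are at most $k!\,(kt)^k\le m/4$ colours, so four indices have the same colour. Rename them $0,1,2,3$. Renumber the $a_i$ so that the common local sequence is $1,\dots,k$. Let $\alpha_i$ be the piece of $a_i$ containing $x_{i0},\dots,x_{i3}$. The arcs $\alpha_i$ are pairwise disjoint.

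Call $i<k$ a *break* if, for some $j\in\{0,1,2,3\}$, the part of $b_j$ between $y_{ij}$ and $y_{i+1,j}$ meets another of $b_0,\dots,b_3$. These four curves have at most $6t$ mutual crossings, so there are at most $12t$ breaks. Since $k>3(12t+1)$, there are four consecutive indices of which the first three are not breaks. Rename these indices $0,1,2,3$. Let $\beta_j$ be the part of $b_j$ from $y_{0j}$ to $y_{3j}$. The arcs $\beta_0,\dots,\beta_3$ are pairwise disjoint, and $\beta_j$ contains $y_{0j},\dots,y_{3j}$.

*Step 2: parity.* Draw $K_{3,3}$ with vertices $x_{i0}$ and $y_{0j}$, for $i,j\in\{1,2,3\}$. The edge $e_{ij}$ follows $\alpha_i$ from $x_{i0}$ to $x_{ij}$, then runs inside $\Delta_{ij}$ to $y_{ij}$, and then follows $\beta_j$ to $y_{0j}$.

Some two edges $e_{ij}$ and $e_{i'j'}$ with $i\ne i'$ and $j\ne j'$ cross an odd number of times. By Step 1 and the hypothesis on the cells, each of their crossings lies on the $\alpha$-part of one and the $\beta$-part of the other. So, after exchanging the two edges if necessary, the subarcs
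$$\alpha=\alpha_i[x_{i0},x_{ij}]\qquad\text{and}\qquad\beta=\beta_{j'}[y_{0j'},y_{i'j'}]$$
cross an odd number of times.

Let $\tilde\alpha\subseteq\tilde a_i$ be the lift of $\alpha$. The crossings of $\alpha$ with $\beta$ correspond bijectively to the crossings of $\tilde\alpha$ with all the lifts of $\beta$. Hence some lift $\tilde\beta\subseteq g\tilde b_{j'}$ crosses $\tilde\alpha$ an odd number of times.

The end chambers $p,p'$ of $\tilde\alpha$ lie over $\Delta_{i0}$ and $\Delta_{ij}$, which $b_{j'}$ misses. The end chambers $q,q'$ of $\tilde\beta$ lie over $\Delta_{0j'}$ and $\Delta_{i'j'}$, which $a_i$ misses. Thus
$$p,p'\in S(a_i)\setminus gS(b_{j'}),\qquad q,q'\in gS(b_{j'})\setminus S(a_i).$$
Extend $\tilde\alpha$ and $\tilde\beta$ inside their end chambers to the marked points. This creates no new crossing between them. By (O2), $\{p,p'\}$ and $\{q,q'\}$ interleave, so $a_i$ and $b_{j'}$ are linked. ∎

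We now use random sampling in the manner of Clarkson and Shor [CS].

**Lemma 7.** *At most $8k^2t\,(2\eta)^{1/k}n^2$ pairs of curves are undecided.*

*Proof.* Let $Q$ be the number of undecided pairs. For each of them, fix a cell that meets both curves. Keep each curve independently with probability $\theta=1/(2\eta n)$. The number $Z$ of kept curves has mean $\mu=1/(2\eta)\ge1$, and $\mathbb EZ^2\le2\mu^2$.

Say that an undecided pair *survives* if both of its curves are kept and no other kept curve meets its cell. This has probability at least $\theta^2(1-\theta\eta n)=\theta^2/2$.

By Lemma 6, the surviving pairs form a $K_{k,m}$-free graph. Since $m^{1/k}\le2k^2t$, this graph has at most $2k^2tZ^{2-1/k}$ edges. Jensen's inequality now gives
$$\tfrac12Q\theta^2\le2k^2t\,(\mathbb EZ^2)^{1-1/(2k)}\le4k^2t\,\mu^{2-1/k}.$$
Substituting $\theta=\mu/n$ proves the lemma. ∎

## 6. There are few types

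**Lemma 8.** *For every integer $\Lambda\ge2N$, the curves $c$ with $|S(c)|\le\Lambda$ have at most $\Lambda^{O(t^2)}$ types.*

Przytycki [P] proved a polynomial bound on the number of homotopy classes of $t$-intersecting arcs that end at punctures. Our curves have free endpoints, so one curve can avoid a crossing by going around the end of another. The random choice in Step 2 below deals with this.

There are at most $\Lambda$ cells, so we may fix the starting cell $\Delta$. Let $\mathcal C'$ be the set of curves that start in $\Delta$ and have $|S(c)|\le\Lambda$. Root $\mathcal T$ at $o=o_\Delta$. Write $I(u)$ for the set of descendants of $u$ in $\mathcal T$, including $u$. Put
$$U=\bigcup_{c\in\mathcal C'}S(c).$$
This is a rooted subtree of depth less than $\Lambda$. By Sauer–Shelah, Lemma 8 follows from the next two claims.

**Claim A.** *The sets $S(c)$, $c\in\mathcal C'$, shatter no set of $4t+4$ chambers.*

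*Proof.* Suppose that they shatter $p_1,\dots,p_{4t+4}$, listed in cyclic order. Choose $a,b$ so that, among these chambers, $\tilde a$ meets exactly the odd-numbered ones and $\tilde b$ exactly the even-numbered ones. The sets
$$(\tilde a\setminus\tilde b)\cup\bigcup_{i\text{ odd}}p_i\qquad\text{and}\qquad(\tilde b\setminus\tilde a)\cup\bigcup_{i\text{ even}}p_i$$
are disjoint. Since $|\tilde a\cap\tilde b|\le t$, each has at most $t+1$ path components.

For each $p_i$ in turn, write down the component that contains it. This gives a word on at most $2t+2$ letters with no equal adjacent letters. By (O2), it has no subsequence $xyxy$. Its length is therefore at most $4t+3$, a contradiction. ∎

**Claim B.** *Put $h=t+1$ and $M=5h2^h\Lambda$. Then $|U|<M^2\Lambda^{6h+3}=\Lambda^{O(t)}$.*

*Proof.* Suppose not. We will find two curves with $h$ common points.

*Label* each non-root chamber by the edge of $G$, together with the direction of crossing, through which it is entered from its parent. There are at most $\Lambda$ labels. Chambers with the same label lie over the same cell. Distinct children of a chamber have distinct labels.

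*Step 1: nested forks.* Let $U'=\{u\in U:|I(u)\cap U|\ge M\}$. Every vertex of $U\setminus U'$ lies in a subtree of $U$ of size less than $M$ hanging from a vertex of $U'$. Hence $|U|\le2\Lambda M|U'|$. So there is a set $F_0\subseteq U'$ of chambers of equal depth with $|F_0|\ge M\Lambda^{6h}$.

We construct sets $F_1,\dots,F_h$, each consisting of chambers of equal depth, with $|F_j|\ge M\Lambda^{6(h-j)}$.

Given $F_{j-1}$, call a chamber a *fork* if at least two of its children have descendants in $F_{j-1}$. The tree spanned by $o$ and $F_{j-1}$ has degrees at most $\Lambda$. So there are at least $|F_{j-1}|/\Lambda$ forks, and at least $|F_{j-1}|/(2\Lambda)$ of them are not the root. For each of these forks $u$, choose two such children $u^0,u^1$, and choose
$$f_{j,i}(u)\in I(u^i)\cap F_{j-1}\qquad(i=0,1).$$
Classify the forks $u$ by their depth and by the labels of $u$, $u^0$ and $u^1$. Let $F_j$ be the largest class. Then $|F_j|\ge|F_{j-1}|/(2\Lambda^5)\ge|F_{j-1}|/\Lambda^6$, as required.

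*Step 2: avoiding the ends.* For each $x\in U$, fix a curve $c(x)\in\mathcal C'$ with $x\in S(c(x))$. Choose $u,v\in F_h$ uniformly and independently. For each $\sigma\in\{0,1\}^h$, define
$$u_h=u,\quad v_h=v,\qquad u_{j-1}=f_{j,\sigma_j}(u_j),\quad v_{j-1}=f_{j,1-\sigma_j}(v_j).$$
Again for each $\sigma$, choose $x\in I(u_0)\cap U$ and $y\in I(v_0)\cap U$ uniformly and independently, and put $a=c(x)$ and $b=c(y)$. For $1\le j\le h$, let $g_j$ be the unique deck transformation with $g_jv_j=u_j$. We suppress the dependence of these objects on $\sigma$.

We claim that, with positive probability,
$$g_jo,\ g_jy\notin S(a)\quad\text{and}\quad g_j^{-1}o,\ g_j^{-1}x\notin S(b)\qquad\text{for all }\sigma\text{ and }j.\tag{1}$$

Fix $\sigma$ and $j$, and condition on $u$ and $x$. This fixes $u_j$ and $S(a)$. Distinct values of $v$ have disjoint sets of descendants, so they give distinct $v_j$. They therefore give distinct $g_j$, and distinct chambers $g_jo$. Since $|F_h|\ge M$, we get $\Pr[g_jo\in S(a)]\le\Lambda/M$.

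Next, condition on $u$, $v$ and $x$. Then $g_j$ and $S(a)$ are fixed, while $y$ is uniform on at least $M$ chambers. So $\Pr[g_jy\in S(a)]\le\Lambda/M$.

The other two events are symmetric to these. The total probability of failure is at most $4h2^h\Lambda/M<1$. Fix an outcome satisfying (1). Since $o\in S(a)$, we always have $g_jo\ne o$.

*Step 3: forcing crossings.* We choose $\sigma_h,\sigma_{h-1},\dots,\sigma_1$ in this order. When $\sigma_j$ is to be chosen, $u_j$, $v_j$ and $g_j$ are already determined.

Because the labels agree, $g_j$ maps the parent of $v_j$ to the parent of $u_j$, and it maps $I(v_j^i)$ onto $I(u_j^i)$ for $i=0,1$. Thus $o$ and $g_jo$ are distinct chambers outside $I(u_j)$. By (O1), $I(u_j)$ is a cyclic interval, and it contains the disjoint intervals $I(u_j^0)$ and $I(u_j^1)$. We can therefore choose $\sigma_j$ so that
$$\{o,p\}\text{ and }\{g_jo,q\}\text{ interleave for all }p\in I(u_j^{\sigma_j}),\ q\in I(u_j^{1-\sigma_j}).$$

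Consider $x,y,a,b$ for the resulting $\sigma$. For every $j$,
$$x\in I(u_j^{\sigma_j})\qquad\text{and}\qquad g_jy\in I(u_j^{1-\sigma_j}).\tag{2}$$
So $\{o,x\}$ and $\{g_jo,g_jy\}$ interleave. By (1), these pairs show that $S(a)$ and $g_jS(b)$ are linked. Lemma 5 gives $\tilde a\cap g_j\tilde b\ne\emptyset$ for $j=1,\dots,h$.

No $g_j$ is the identity, and distinct lifts of a simple arc are disjoint. Hence $a\ne b$. By (2), the last common ancestor of $x$ and $g_jy$ is $u_j$. The $u_j$ are distinct, so the $g_j$ are distinct.

A point of $a\cap b$ has exactly one lift on $\tilde a$ and exactly one on $\tilde b$. It therefore accounts for only one deck transformation $g$ with $\tilde a\cap g\tilde b\ne\emptyset$. Thus $|a\cap b|\ge h=t+1$, a contradiction. ∎

## 7. Proofs of the theorems

**Proposition 9.** *Let $0<\varepsilon\le1/2$. After removing at most $\varepsilon n$ exceptional curves, one can partition $\mathcal C$ into at most $J=(t/\varepsilon)^{O(t^3)}$ classes so that at most $\varepsilon n^2$ pairs of curves are bad. Here a pair of non-exceptional curves is bad if its two classes, which may coincide, do not form a homogeneous pair.*

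*Proof.* Put $\eta=\frac12\big(\varepsilon/(8k^2t)\big)^k$, so that $1/\eta=(t/\varepsilon)^{O(t)}$. If $n<A/\eta$, use singleton classes. Otherwise apply Lemma 4, which gives $N=(t/\varepsilon)^{O(t)}$.

Call a curve exceptional if it crosses $G$ more than $N/\varepsilon$ times. There are at most $\varepsilon n$ such curves. Every other curve satisfies $|S(c)|\le\Lambda:=\lceil N/\varepsilon\rceil+1$. Partition these curves by type. By Lemma 8, there are at most $\Lambda^{O(t^2)}=(t/\varepsilon)^{O(t^3)}$ classes.

If a pair of curves is separated or linked, then its two classes form a homogeneous pair. So every bad pair is undecided, and Lemma 7 bounds their number by $\varepsilon n^2$. ∎

**Proof of Theorem 1.** Apply Proposition 9 with $\varepsilon'=\varepsilon/7$. For $C$ large enough, $K\ge J/\varepsilon'$. List the curves class by class, with the exceptional curves last, and cut the list into $K$ consecutive parts forming an equipartition. Each part has at least $n/(2K)$ curves.

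At most $J+2\varepsilon'K$ parts are not contained in a class. A non-homogeneous pair of the remaining parts accounts for at least $n^2/(4K^2)$ bad pairs of curves, so there are at most $4\varepsilon'K^2$ such pairs of parts. In total, the number of non-homogeneous pairs is at most
$$(J+2\varepsilon'K)K+4\varepsilon'K^2\le\varepsilon K^2.\qquad∎$$

**Proof of Theorem 2.** Replace every curve of $R_i$ by $\prod_{j\ne i}|R_j|$ close, pairwise disjoint parallel copies. The family stays generic and $t$-intersecting, and a solution for the copies gives one for the original curves. So we may assume that all the $R_i$ have the same size $n_0$.

Apply Proposition 9 to their union, with $n=\ell n_0$ and $\varepsilon=\delta/(4\ell^2)$. Choose $(c_1,\dots,c_\ell)\in R_1\times\dots\times R_\ell$ uniformly at random. Each of the following events has probability at most $\delta/4$:

- some $c_i$ is exceptional;
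- some pair $c_i,c_j$ is bad;
- for some $i$, the class of $c_i$ contains fewer than $\delta n_0/(4\ell J)$ members of $R_i$.

So some tuple with intersection graph $H\in\mathcal H$ avoids all three events. Let $R_i'$ be the intersection of $R_i$ with the class of $c_i$. Every pair $R_i',R_j'$ is homogeneous, so every tuple in the product has intersection graph $H$. Finally, $\delta/(4\ell J)\ge(\delta/(t\ell))^{Ct^3}$ for $C$ large enough. ∎

**Proof of Theorem 3.** Two Jordan regions meet if and only if their boundaries meet or one contains the boundary of the other. The reduction in Section 2 and the passage to parallel copies both preserve which pairs of regions meet. It therefore suffices to prove Proposition 9 for regions with generic boundaries.

Turn each boundary into a curve by deleting a tiny arc that contains no crossing. When constructing $G$, we may make it miss these gaps. Indeed, apply Lemma 4 after shrinking each gap to a point, counted as two endpoints, and open the gaps afterwards. Its proof is unchanged.

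Refine the type of each boundary by recording the chamber in which its lift ends, and whether the region contains one fixed vertex of $G$. This multiplies the number of types by at most $2\Lambda$. The end chamber determines the parity of the number of crossings with every edge of $G$. Since $G$ is connected, the refined type determines which vertices of $G$ lie in the region.

Linked boundaries still intersect. If $\partial a$ and $\partial b$ are separated, then $a$ contains $\partial b$ exactly when it contains a vertex of $G$ incident to the starting cell of $\partial b$. So in both cases the refined types determine whether the regions meet. Every bad pair is again undecided, and Lemma 7 applies. ∎

## 8. Lower bounds

**Proposition 10.** *Let $t\ge2$ and $d=\lfloor t/2\rfloor$.*

1. *The constant in the conjecture satisfies $c_t\le2^{-d}$.*
2. *For $0<\varepsilon\le1/64$, there is a $t$-intersecting family for which the conclusion of Theorem 1 fails for every $K$ with $1/\varepsilon\le K\le(64\varepsilon)^{-d}$.*

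*Proof.* For $x\in\{1,\dots,q\}^d$, put $P_x=\{(i-1)q+x_i:1\le i\le d\}$, and choose distinct numbers $\lambda_x>0$. The red curve $r_x$ is the graph of
$$s\mapsto\lambda_x\min\{1,\,3\operatorname{dist}(s,P_x)\},\qquad0\le s\le dq+1.$$
The blue curve $b_x$ is its reflection in the horizontal axis. These $n=2q^d$ curves are $2d$-intersecting. Moreover, $r_x$ meets $b_y$ if and only if $x_i=y_i$ for some $i$. So each curve meets at most a $d/q$ fraction of the curves of the other colour.

(1) Take $q=d2^d$. Each side of a completely intersecting red–blue pair has density at most $2^{-d}$. In a completely disjoint pair, the two sides use disjoint sets of values in every coordinate. The product of their densities is then at most $4^{-d}$.

(2) Take $q=\lfloor d/(16\varepsilon)\rfloor\ge d/(32\varepsilon)$. Then $K\le(q/(2d))^d$, so each part of an equipartition contains at least $(2d)^d$ curves of one colour. Some coordinate takes at least $2d$ values on these curves.

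At least a $2d/q$ fraction of the other colour meets one of them, and at most a $d/q$ fraction meets all of them. Hence at least $dn/(2q)\ge8\varepsilon n$ curves meet some but not all of them. These curves occupy at least $4\varepsilon K-1\ge3\varepsilon K$ other parts. So at least $\frac32\varepsilon K^2$ pairs of parts are not homogeneous. ∎
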